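\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem*{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\RP}{\mathbb{R}P}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\BU}{\mathrm{BU}}
\newcommand{\EU}{\mathrm{EU}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sympl}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Compact Lie Groups Have No Small Triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every triangulation of $\SU(n)$, $\SO(n)$, $\Spin(n)$ or $\Sympl(n)$ has at least $\exp(cn/\ln^6 n)$ vertices. For the simply connected groups, the previously known lower bounds were cubic in $n$. More generally, $\exp(D^{1/2-o(1)})$ vertices are needed for every compact connected Lie group of dimension $D$, and for every irreducible symmetric space of compact type and dimension $D$ other than the sphere. Over the latter class the exponent $1/2$ is optimal. All the lower bounds hold for any simplicial complex of the given homotopy type.
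\end{abstract}

\maketitle

\section{Introduction and Results}

\subsection{Introduction}
Every closed smooth manifold can be triangulated, and one would like to know how many vertices this takes. Lower bounds usually pass through the \emph{covering type} $\ct(X)$ of Karoubi and Weibel~\cite{KW}, which equals the least number of vertices of a simplicial complex homotopy equivalent to $X$ (see~\cite{GMP1}). The $D$-sphere has covering type $D+2$. For most other classical families of manifolds, the first question is whether the number of vertices can be polynomial in the dimension.

We answer this question for compact Lie groups and irreducible symmetric spaces. Govc, Marzantowicz and Pave\v{s}i\'c studied these spaces by means of cup products and category weight~\cite{GMP1,GMP2,GMP3}, and showed for instance that $\ct(\SU(n))\geq(2/3-o(1))n^3$. Duan, Marzantowicz and Zhao~\cite{DMZ} derived a bound of the same order for all simple groups.

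\begin{proposition}[Duan--Marzantowicz--Zhao, 2020]
A compact simple Lie group $G$ of rank $l$ and dimension $D$ satisfies $\ct(G)\geq (l+1)(D+2)/2$.
\end{proposition}

\noindent
These arguments extend the one that Arnoux and Marin~\cite{AM} gave for projective spaces, and the bounds they produce are polynomial in $D$.

Much more is known about real projective space. Adiprasito, Avvakumov and Karasev~\cite{AAK} triangulated $\RP^D$ with $\exp(O(\sqrt D\ln D))$ vertices, and Frick et al.~\cite{Frick} recently proved a superpolynomial lower bound. In related work, Zhang~\cite{Zhang} bounds the $\mathbb Z_2$-index of a sign matrix by a constant times the product of the logarithms of its two dimensions. These lower bounds concern a double cover, that is, a cohomology class of degree one. A simply connected group has no such class. Moreover, the rational cohomology classes of $\SU(n)$ of bounded degree generate a subring of bounded dimension.

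\subsection{Main result}
We replace the cubic bound by one that is almost exponential in the rank. Throughout, $c$ denotes a positive absolute constant.

\begin{thm}[Main Result]
Let $X$ be an irreducible Riemannian symmetric space of compact type and dimension $D$, for example a compact connected Lie group with simple Lie algebra. If $X$ is not a sphere, then
\[
\ct(X)\geq \exp\big(c\sqrt D/\ln^6 D\big).
\]
In particular, for $n\geq3$ every triangulation of $\SU(n)$, $\SO(n)$, $\Spin(n)$ or $\Sympl(n)$ has at least $\exp(cn/\ln^6n)$ vertices.
\end{thm}

Thus the spheres form the only infinite family of such spaces with triangulations of polynomial size. Together with~\cite{AAK}, the theorem shows that the smallest triangulation of any other space in this class of dimension $D$ has $\exp(D^{1/2+o(1)})$ vertices. Theorem~\ref{thm:groups} extends the lower bound to all compact connected Lie groups, with a larger power of the logarithm. We do not prove a matching upper bound for the groups themselves.

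The proof has two parts. First, if a complex has $N$ vertices, then its map to its $q$-th Postnikov section factors through a complex of dimension $(q+2)^{O(1)}\ln^2N$. Second, the whole mod $3$ cohomology of $\U(n)$ comes from a Postnikov section with $q=O(\ln n)$, although its generators have degrees up to $2n-1$. We deduce the second fact from Singer's computation of the cohomology of the connective covers of $\BU$~\cite{Singer}.

The first part combines concentration of measure, a Morse index estimate, and a choice of random cone points of the kind used in Gromov's overlap theorem~\cite{Gromov}. As far as we know, Morse theory was first used for vertex bounds of this kind in~\cite{Frick}, and we claim no priority for that idea.

\section{Triangulations of Lie Groups and Symmetric Spaces}

\subsection{Background}
Let $K$ be a simplicial complex with vertex set $V$, where $|V|=N$. The empty set counts as a face. We write $\Delta$ for the simplex of probability vectors on $V$ and $\Delta^\circ$ for its relative interior. The realization $|K|\subseteq\Delta$ consists of the vectors whose support is a face. A path-connected space $Y$ is \emph{$q$-truncated} if $\pi_j(Y)=0$ for all $j>q$.

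We use two standard inequalities~\cite[Corollary 3.2 and Theorem 6.2]{BLM}. Suppose that $S$ is a function of $t$ independent random variables, and that changing one variable changes $S$ by at most $1$. Then, for $u>0$,
\begin{equation}\label{eq:conc}
\Var S\leq t/4\qquad\text{and}\qquad \Prob(S>\E S+u)\leq \exp(-2u^2/t).
\end{equation}
For Morse theory we refer to~\cite{Milnor}, for the cohomology of the classical groups to~\cite{Borel}, and for symmetric spaces to~\cite{Helgason}.

\subsection{Maps to truncated spaces}

\begin{theorem}\label{thm:factor}
Let $K$ be a simplicial complex with $N$ vertices, let $q\geq1$, and let $Y$ be $q$-truncated. Every map $f\colon|K|\to Y$ factors up to homotopy through a CW complex of dimension at most
\[
h(q,N)=216\,(q+2)^{10}\ln(q+2)\,(2+\ln N)^2 .
\]
Consequently, if a map $X\to Y$ is nonzero on $H^e(\,\cdot\,;\F)$ for some field $\F$, and $\ct(X)$ is finite, then $e\leq h(q,\ct(X))$.
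\end{theorem}

We will place a copy of $|K|$ in an open set $\Omega\subseteq\Delta^\circ$. Lemma~\ref{lem:extend} extends $f$ over compact subsets of $\Omega$, and Lemma~\ref{lem:morse} finds a compact subset of small homotopy dimension that contains the copy.

\subsection*{Words and their defect}
Fix the parameters
\[
r=q+2,\qquad u=\lceil 3r^4\ln r\rceil,\qquad s=3ru,\qquad t=rs=3r^2u .
\]
A \emph{word} is a finite sequence of elements of $V$, with repetitions allowed. Its \emph{defect} $d(w)$ is the least number of positions that must be deleted so that the remaining letters form a face of $K$. Changing one letter changes the defect by at most $1$, and passing to a subword does not increase it.

For $x\in\Delta$, let $W$ be a word of $t$ independent letters with law $x$. Put
\[
\Phi(x)=\E\, d(W),\qquad \Omega=\{x\in\Delta^\circ:\Phi(x)<u\}.
\]
The function $\Phi$ is a polynomial, so $\Omega$ is open. By~\eqref{eq:conc},
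\begin{equation}\label{eq:tail}
\Prob\big(d(W)>2u\big)\leq\gamma:=\exp(-2u^2/t)\qquad\text{for all }x\in\Omega .
\end{equation}
Let $x^0$ be the uniform distribution on $V$, and define the affine embedding
\[
\iota(x)=\Big(1-\frac1{2t}\Big)x+\frac1{2t}\,x^0 .
\]
If $x$ is supported on a face $\sigma$, then a letter with law $\iota(x)$ lies outside $\sigma$ with probability at most $1/(2t)$. Hence
\begin{equation}\label{eq:onK}
\Phi\leq 1/2\quad\text{on }\iota(|K|),
\end{equation}
and in particular $\iota(|K|)\subseteq\Omega$.

\subsection*{Extending the map}

\begin{lemma}\label{lem:extend}
Let $Z$ be a compact polyhedron with $\iota(|K|)\subseteq Z\subseteq\Omega$. There is a map $F\colon Z\to Y$ such that $F\circ\iota\colon|K|\to Y$ is homotopic to $f$.
\end{lemma}

\begin{proof}
Triangulate $Z$ so that $\iota(|\sigma|)$ is a subcomplex for every $\sigma\in K$. All coordinates are bounded away from zero on $Z$. After subdividing, we may therefore assume that
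\begin{equation}\label{eq:mesh}
x_v\leq 2^{1/t}x'_v\qquad\text{for all $v\in V$ and all $x,x'$ in a common simplex.}
\end{equation}
Let $Z'$ be the $(r-1)$-skeleton, and let $x^\tau$ be the barycenter of a simplex $\tau$. A \emph{chain} is a sequence $C=(\tau_1\subsetneq\dots\subsetneq\tau_j)$ of nonempty simplices of $Z'$. Its length satisfies $1\leq j\leq r$.

\smallskip
\emph{Step 1: a word for each simplex.}
We assign a word $w_\tau$ of length $s$ to each simplex $\tau$ of $Z'$. For a chain $C$ as above, let $w_C$ be the concatenation $w_{\tau_1}\cdots w_{\tau_j}$. Put
\[
\beta(C)=\Prob\big(d(w_CW')>2u\big),
\]
where $W'$ consists of $(r-j)s$ independent letters with law $x^{\tau_j}$. With $A=8r^r$, we require the following.
\begin{enumerate}
\item[(a)] Every chain $C$ of length $j$ satisfies $\beta(C)\leq A^j\gamma$.
\item[(b)] If $\tau\subseteq\iota(|\sigma|)$ with $\sigma\in K$, then all letters of $w_\tau$ belong to $\sigma$.
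\end{enumerate}

We proceed by induction on $\dim\tau$. Suppose that the words of all simplices of smaller dimension have been fixed, and draw the letters of $w_\tau$ independently with law $x^\tau$. Let $C$ be a chain of length $j$ ending in $\tau$. If $j=1$, then $\E\beta(C)\leq\gamma$ by~\eqref{eq:tail}. If $j>1$, let $C'$ be $C$ with $\tau$ removed. Then $\E\beta(C)$ is the probability that $w_{C'}$, followed by $(r-j+1)s$ independent letters with law $x^\tau$, has defect greater than $2u$. Comparing the laws $x^\tau$ and $x^{\tau_{j-1}}$ by~\eqref{eq:mesh} gives $\E\beta(C)\leq2\beta(C')$.

In both cases $\E\beta(C)\leq 2A^{j-1}\gamma$. By Markov's inequality, (a) fails for $C$ with probability at most $2/A$. A chain ending in $\tau$ is determined by the index at which each vertex of $\tau$ first appears, so there are at most $r^r$ such chains. Thus (a) fails for one of them with probability at most $1/4$.

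If $\tau\subseteq\iota(|K|)$, it suffices to check (b) for the smallest face $\sigma$ with $\tau\subseteq\iota(|\sigma|)$. It fails with probability at most $s/(2t)\leq1/2$. Hence some choice of $w_\tau$ satisfies both requirements, which completes the induction.

Since $r\geq3$, we have $\ln 8<r\ln r$, and so
\[
r\ln A<2r^2\ln r\leq \frac{2u}{3r^2}=\frac{2u^2}{t}.
\]
This says that $A^r\gamma<1$. By (a), every $w_C$ is then a subword of a word of defect at most $2u$, so $d(w_C)\leq 2u$. For each chain $C$, delete at most $2u$ positions of $w_C$ so that the remaining letters form a face $\sigma_C\in K$.

\smallskip
\emph{Step 2: a map $Z'\to|K|$.}
The chains are the vertices of the second barycentric subdivision of $Z'$. Let $b_C(z)$ be the barycentric coordinates of $z\in Z'$ in this subdivision, and call $C$ \emph{active} at $z$ if $b_C(z)>0$. The active chains are totally ordered by inclusion, so there are at most $r$ of them. For $v\in V$, define the continuous function
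\[
g_v(z)=\max\Big\{0,\ \frac1r-\sum_{C:\,v\notin\sigma_C}b_C(z)\Big\}.
\]
Some active chain $C_0$ has $b_{C_0}(z)\geq1/r$, and then $g_v(z)=0$ for all $v\notin\sigma_{C_0}$.

The numbers $g_v(z)$ do not all vanish. Indeed, let $\tau$ belong to the smallest active chain. The word $w_\tau$ is a block of $w_C$ for every active $C$, and these chains together delete at most $2ur<s$ of its positions. The letter $v$ in a surviving position lies in $\sigma_C$ for every active $C$, so $g_v(z)=1/r$. Normalizing $(g_v(z))_{v\in V}$ to have sum $1$ therefore defines a continuous map $g\colon Z'\to|K|$.

Now let $z\in Z'\cap\iota(|\sigma|)$ with $\sigma\in K$. The active chains consist of simplices of $\iota(|\sigma|)$, so (b) gives $\sigma_{C_0}\subseteq\sigma$ and $g(z)\in|\sigma|$. Pull back the triangulation of $\iota(|K|)$ to a subdivision of $K$. On the $(r-1)$-skeleton of this subdivision, $g\circ\iota$ is homotopic to the inclusion by a straight-line homotopy in $|K|$.

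\smallskip
\emph{Step 3: the higher cells.}
Every simplex of $Z$ outside $Z'$ has a boundary sphere of dimension at least $r-1=q+1$. As $Y$ is $q$-truncated, $f\circ g$ extends simplex by simplex to a map $F\colon Z\to Y$. For the same reason, the homotopy between $F\circ\iota$ and $f$ extends from the $(r-1)$-skeleton to all of $|K|$.
\end{proof}

\subsection*{The Morse index}

\begin{lemma}\label{lem:morse}
There is a compact set $M$ with $\iota(|K|)\subseteq M\subseteq\Omega$ that is homotopy equivalent to a CW complex of dimension at most $h(q,N)$.
\end{lemma}

\begin{proof}
Put $\lambda=2(2+\ln N)/u$. Choose $\varepsilon>0$ so that $-\varepsilon\sum_v\ln x_v\leq1/2$ on $\iota(|K|)$. For $a\in[0,1/2]^V$, consider the smooth function
\[
\Psi(x)=\lambda\Phi(x)+\sum_v x_v\ln x_v-\varepsilon\sum_v\ln x_v+\sum_v a_vx_v
\]
on $\Delta^\circ$. It tends to $+\infty$ at the boundary, so its sublevel sets are compact. By Sard's theorem we may fix $a$ so that $\Psi$ is a Morse function.

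The second term of $\Psi$ lies in $[-\ln N,0]$, and the last two terms are nonnegative. By~\eqref{eq:onK}, we have $\Psi\leq\lambda/2+1$ on $\iota(|K|)$. Choose a regular value $b\in(\lambda/2+1,\lambda/2+2)$, and let $M=\{\Psi\leq b\}$. Then $\iota(|K|)\subseteq M$. For $x\in M$,
\[
\Phi(x)\leq\frac{b+\ln N}{\lambda}<\frac12+\frac u2\leq u ,
\]
so $M\subseteq\Omega$. By Morse theory~\cite[\S3]{Milnor}, $M$ is homotopy equivalent to a CW complex with one $k$-cell for each critical point of index $k$ in $M$. It remains to bound $k$.

Let $x$ be a critical point of index $k\geq1$, and let $W=(W_1,\dots,W_t)$ have independent letters with law $x$. A tangent vector at $x$ can be written as $(x_v\psi(v))_{v\in V}$, where $\psi\colon V\to\mathbb R$ has mean zero with respect to $x$. For small real $y$,
\[
\Phi(x+yx\psi)=\E\Big[d(W)\prod_{j=1}^t\big(1+y\psi(W_j)\big)\Big].
\]
The second derivative of $\Phi$ in this direction is therefore $2\E[d(W)Q_\psi]$, where
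\[
Q_\psi=\sum_{1\leq j<l\leq t}\psi(W_j)\psi(W_l).
\]
The second derivative of $\sum_v x_v\ln x_v$ is $\sum_v x_v\psi(v)^2$. The last two terms of $\Psi$ are convex.

Take a $k$-dimensional subspace on which the Hessian of $\Psi$ is negative definite, and let $\psi_1,\dots,\psi_k$ be a basis of it that is orthonormal in $L^2(x)$. Then $2\lambda\E[d(W)Q_{\psi_i}]+1<0$ for every $i$. So $Q=\sum_iQ_{\psi_i}$ satisfies
\[
\E[d(W)Q]<-\frac{k}{2\lambda}.
\]
The variables $\psi_i(W_j)\psi_i(W_l)$, for $1\leq i\leq k$ and $j<l$, are orthonormal and have mean zero. Hence $\E Q=0$ and $\E Q^2=k\binom t2$. By the Cauchy--Schwarz inequality and~\eqref{eq:conc},
\[
\frac{k^2}{4\lambda^2}\leq \Var d(W)\cdot\E Q^2\leq\frac t4\cdot\frac{kt^2}{2}.
\]
Since $t=3r^2u$ and $u\leq4r^4\ln r$, we conclude that
\[
k\leq\frac{\lambda^2t^3}{2}=54\,r^6u\,(2+\ln N)^2\leq h(q,N).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:factor}]
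Take $M$ from Lemma~\ref{lem:morse} and a compact polyhedron $Z$ with $M\subseteq Z\subseteq\Omega$. By Lemma~\ref{lem:extend}, $f$ is homotopic to a composite $|K|\to M\subseteq Z\to Y$. The last assertion follows by taking $|K|\simeq X$ with $N=\ct(X)$, since $M$ has no cohomology above degree $h(q,N)$.
\end{proof}

\subsection{The unitary group modulo $p$}
Let $p$ be an odd prime, and take cohomology with coefficients in $\F_p$. Write $\U$ for the infinite unitary group and $\pi\colon\EU\to\BU$ for its universal bundle. Let $\xi_i\in H^{2i-1}(\U)$ be the suspension of the Chern class $c_i$. It is defined by
\begin{equation}\label{eq:susp}
\delta\xi_i=\pi^*c_i\in H^{2i}(\EU,\U),
\end{equation}
where $\delta$ is the connecting homomorphism. The classes $\xi_i$ are primitive, and $\xi_1,\dots,\xi_n$ restrict to exterior generators of $H^*(\U(n))$.

Let $\BU\langle2m\rangle\to\BU$ be the $(2m-1)$-connected cover, and let $s_p(j)$ be the sum of the digits of $j$ in base $p$. We need the following part of Singer's computation~\cite{Singer}. The corresponding computation for $p=2$ is due to Stong~\cite{Stong}.

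\begin{proposition}[Singer, 1968]\label{prop:singer}
The algebra $H^*(\BU)$ has polynomial generators $\theta_{2i}$ of degree $2i$, for $i\geq1$, such that $\theta_{2i}$ restricts to zero on $\BU\langle2m\rangle$ whenever $s_p(i-1)<m-1$.
\end{proposition}

\begin{lemma}\label{lem:unitary}
Let $n\geq2$ and $q=2(p-1)\lceil\log_pn\rceil+2$. There are a simple $q$-truncated space $P$ and a map $\U\to P$ whose image in cohomology contains $\xi_1,\dots,\xi_n$.
\end{lemma}

\begin{proof}
Put $m=(p-1)\lceil\log_pn\rceil+2$, so that $q=2m-2$. For $i\leq n$, the number $i-1$ has at most $\lceil\log_pn\rceil$ digits, and hence $s_p(i-1)<m-1$. The classes $c_1,\dots,c_n$ are polynomials in $\theta_2,\dots,\theta_{2n}$ without constant term. By Proposition~\ref{prop:singer}, they vanish on $\BU\langle2m\rangle$.

Let $P$ be the total space of the pullback of $\EU$ to $\BU\langle2m\rangle$, and let $\U\to P$ be the inclusion of a fiber. The space $P$ is the homotopy fiber of $\BU\langle2m\rangle\to\BU$. This is a map of simply connected spaces, so $P$ is connected and simple. The map is injective on all homotopy groups and bijective in degrees at least $2m$, so $\pi_j(P)=0$ for $j\geq2m-1$.

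Pulling back~\eqref{eq:susp} gives $\delta\xi_i=0$ in $H^{2i}(P,\U)$ for $i\leq n$. By the exact sequence of the pair, $\xi_i$ extends to $P$.
\end{proof}

The next lemma collects classical facts. The Cartan embedding is used in it as in the work of Harris~\cite{Harris}. The threshold $248$ is the largest dimension of an exceptional symmetric space.

\begin{lemma}\label{lem:products}
Let $X$ be one of
\[
\SU(n),\quad \Spin(n),\quad \Sympl(n/2),\quad \SU(n)/\SO(n),\quad \SU(n)/\Sympl(n/2),
\]
where $n$ is even in the symplectic cases, and suppose that $D=\dim X>248$. Then $n\leq D$, and there is a map from $X$ to the space $P$ of Lemma~\ref{lem:unitary} that is nonzero on $H^e$ for some $e\geq D/3$.
\end{lemma}

\begin{proof}
In each case we give a map $\varphi\colon X\to\U(n)\subset\U$ and a set $I\subseteq\{1,\dots,n\}$ with $\prod_{i\in I}\varphi^*\xi_i\neq0$. By Lemma~\ref{lem:unitary}, this product is pulled back from $P$. Put $l=\lfloor(n-1)/2\rfloor$.

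For the three groups, let $\varphi$ be the standard representation and let $I=\{2,4,\dots,2l\}$. Since $p$ is odd, the classes $\varphi^*\xi_i$ with $i\in I$ are part of a system of exterior generators of $H^*(X)$; see~\cite{Borel}. Their product is therefore nonzero.

For the two quotients, write $X=\SU(n)/H$. The subgroup $H$ is the fixed group of an involution $\kappa$, which is complex conjugation followed by an inner automorphism. Thus $\kappa^*\xi_i=(-1)^i\xi_i$. Put $\varphi(gH)=g\kappa(g)^{-1}$ and $I=\{3,5,\dots,2l+1\}$. As $\xi_i$ is primitive, the pullback of $\varphi^*\xi_i$ to $\SU(n)$ is
\[
\xi_i-\kappa^*\xi_i=2\xi_i\qquad(i\in I).
\]
The product of these classes is nonzero in $H^*(\SU(n))$, so the product of the $\varphi^*\xi_i$ is nonzero in $H^*(X)$.

In every case the product has degree $e\geq2l^2\geq(n-2)^2/2$. We also have $\binom n2-1\leq D\leq n^2$. Since $D>248$, it follows that $16\leq n\leq D$ and $e\geq n^2/3\geq D/3$.
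\end{proof}

\subsection{Irreducible symmetric spaces}

\begin{proof}[Proof of the Main Result]
Since $\ct(X)\geq2$, any bounded range of dimensions can be covered by decreasing $c$. So let $D$ be large, and in particular $D>248$. Let $\widetilde X$ be the universal cover of $X$. If $\widetilde X$ is a sphere, then $X=\RP^D$. Theorem~\ref{thm:factor}, applied to $\RP^D\to\RP^\infty$, gives $D\leq h(1,\ct(X))$, which suffices.

Otherwise, put $q=4\lceil\log_3D\rceil+2$. We claim that some map from $\widetilde X$ to a $q$-truncated space is nonzero on cohomology, with coefficients in a field, in a degree $e\geq D/3$. By Cartan's classification~\cite[Chapter X]{Helgason}, there are four cases.
\begin{enumerate}
\item The space $\widetilde X$ is listed in Lemma~\ref{lem:products}. Apply that lemma with $p=3$.

\item The space $\widetilde X$ is Hermitian. Its K\"ahler class $\omega$ satisfies $\omega^{D/2}\neq0$. Use the map to the Eilenberg--MacLane space $K(\mathbb R,2)$ that represents $\omega$.

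\item The space $\widetilde X$ is the Grassmannian of $a$-planes in $\mathbb H^{a+b}$. Its rational cohomology ring is that of the Grassmannian of $a$-planes in $\mathbb C^{a+b}$, with degrees doubled~\cite{Borel}. It therefore contains a class of degree $4$ whose $ab$-th power is nonzero. The corresponding map to $K(\mathbb Q,4)$ gives $e=4ab=D$.

\item The space $\widetilde X$ is the Grassmannian of oriented $k$-planes in $\mathbb R^{k+k'}$, with $k,k'\geq2$. Put $a=\lfloor k/2\rfloor$ and $b=\lfloor k'/2\rfloor$. The rational Pontryagin classes of the tautological bundle generate a copy of the ring in (3); see~\cite{Borel,Takeuchi,He}. This gives $e=4ab\geq4kk'/9\geq D/3$.
\end{enumerate}
This proves the claim, and Theorem~\ref{thm:factor} gives $D/3\leq h(q,\ct(\widetilde X))$.

The group $\pi_1(X)$ embeds in the quotient of the coweight lattice of the restricted root system by its coroot lattice~\cite[Chapter VII]{Helgason}. That root system is irreducible, so the order of $\pi_1(X)$ is at most $\max\{4,\operatorname{rank}X+1\}\leq D+1$. The universal cover of a simplicial complex homotopy equivalent to $X$ is a simplicial complex homotopy equivalent to $\widetilde X$. Hence $\ct(\widetilde X)\leq(D+1)\ct(X)$, and
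\[
\ln\ct(X)\geq\frac{\sqrt D}{\sqrt{648\ln(q+2)}\,(q+2)^5}-2-\ln(D+1).
\]
Since $q=O(\ln D)$, the right side exceeds $\sqrt D/\ln^6D$ for large $D$. The statement about the classical groups follows because their dimensions are of order $n^2$.
\end{proof}

\subsection{Arbitrary compact Lie groups}
The fundamental group of a semisimple group can be exponentially large in the dimension, so we cannot always pass to the universal cover. We vary the prime instead.

\begin{theorem}\label{thm:groups}
Every compact connected Lie group $G$ of dimension $D\geq2$ satisfies
\[
\ct(G)\geq\exp\big(c\sqrt D/\ln^{11}D\big).
\]
\end{theorem}

\begin{proof}
Again we may assume that $D$ is large. The group $G$ is finitely covered by $T\times G_1\times\dots\times G_k$, where $T$ is a torus and the $G_i$ are simple and simply connected. The covering is an isomorphism on rational cohomology.

Suppose first that $T$ and the factors of dimension at most $248$ have total dimension at least $D/2$. Then $G$ has a nonzero product of degree at least $D/2$ whose factors are rational classes of degree at most $248$. These classes define a map to a $248$-truncated product of Eilenberg--MacLane spaces. Hence $D/2\leq h(248,\ct(G))$, and we are done.

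Otherwise, the simple factors of dimension greater than $248$ have total dimension at least $D/2$. They are classical groups. The center of each has order at most $D$, and this order has at most $\log_2D$ prime divisors. Average over the first $2\lceil\log_2D\rceil$ odd primes. We find a prime $p$ among them such that those of these factors whose center has order prime to $p$ have total dimension at least $D/4$. Let $G'$ be their product.

Chebyshev's estimate gives $p/\ln p=O(\ln D)$, so
\[
q:=2(p-1)\lceil\log_pD\rceil+2=O(\ln^2D).
\]
By Lemma~\ref{lem:products} and the K\"unneth formula, there is a map from $G'$ to a simple $q$-truncated space $Y$ that is nonzero on $H^e(\,\cdot\,;\F_p)$ for some $e\geq D/12$. These properties persist when $Y$ is replaced by its localization at $p$.

Let $Z(G')$ be the center of $G'$. The covering $G'\to G'/Z(G')$ has degree prime to $p$, so it is a $p$-equivalence of simple spaces. By the universal property of localization~\cite{HMR}, our map factors up to homotopy through $G'/Z(G')$. The covering itself factors as $G'\to G\to G'/Z(G')$, because $G'/Z(G')$ is a direct factor of the adjoint group of $G$. We obtain a map $G\to Y$ that is nonzero on $H^e(\,\cdot\,;\F_p)$. Thus $D/12\leq h(q,\ct(G))$ with $q=O(\ln^2D)$, which gives the stated bound.
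\end{proof}

\section{Remarks and Future Directions}

\subsection{The choice of coefficients}
Although $\SU(n)$ has torsion-free cohomology, finite coefficients are essential to the argument. Over $\mathbb Q$, the top class of $\SU(n)$ comes from a $q$-truncated space only if $q\geq2n-1$, and for such $q$ the inequality $n^2-1\leq h(q,N)$ says nothing. Modulo $p$, the value of $q$ needed for $\xi_i$ is bounded in terms of the digit sum of $i-1$, which is logarithmic in $i$. For the same reason it matters that $h(q,N)$ is polynomial in $q$. An exponential dependence would cost a power of $n$.

\subsection{Future directions}
We have not optimized the powers of the logarithm. A better dependence on $q$ in Theorem~\ref{thm:factor} would lower them, and we expect that they can be removed altogether.

\begin{conjecture}
There is a constant $c>0$ such that every compact simple Lie group of rank $l$ has covering type at least $e^{cl}$.
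\end{conjecture}

The exponent $1/2$ in the Main Result is optimal because of $\RP^D$. We do not know whether it is optimal for the groups.

\begin{question}
Does $\SU(n)$ have a triangulation with $\exp(n^{1+o(1)})$ vertices? Is it at least homotopy equivalent to a simplicial complex of this size?
\end{question}

\end{document}
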